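\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{cite}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand{\form}{\mathfrak q}
\newcommand{\front}{\mathfrak f}
\newcommand{\probe}{\mathfrak p}
\newcommand{\iA}{\vartheta}
\DeclareMathOperator\iD{\iota}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\title[P\'olya's conjecture for multiply connected domains]
{An averaged Duistermaat index and P\'olya's conjecture for multiply
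connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  P\'olya conjectured that the Dirichlet eigenvalues of a planar open
  set $\Omega$ satisfy $\lambda_k|\Omega|\geq 4\pi k$, and this was
  recently proved for simply connected domains. We treat open sets with
  any finite number $b$ of holes, assuming nothing about the boundary.
  The conjectured inequality is shown to hold for every $k$ after a
  shift of the index by $Cb\log^2(3+k/b)$, with an absolute constant
  $C$, and to hold without any shift for a set of indices of density
  one. The proofs rest on an average of Duistermaat's triple index,
  which extends the Morse index to dissipative matrices and is
  subadditive under gluing.
\end{abstract}

\maketitle

\section{Introduction}

Counting the eigenvalues of a differential operator below a given level
amounts to computing the Morse index of a quadratic form. One of the
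oldest open questions about this index concerns the Dirichlet Laplacian
on an open set $\Omega\subset\R^2$ of finite area $|\Omega|$. Its
eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ obey Weyl's law
$\lambda_k|\Omega|\sim4\pi k$, and P\'olya \cite{Pol54} conjectured in
1954 that
\begin{equation}
  \label{eq:Polya}
  \frac{\lambda_k|\Omega|}{4\pi}\geq k
  \qquad\text{for all }k\geq1.
\end{equation}
He proved this for domains that tile the plane \cite{Pol61}. For
arbitrary open sets \eqref{eq:Polya} is known up to a constant factor,
namely $1/2$ by Li and Yau \cite{LiYau} and $2/3$ by Speciel \cite{Spe}.
Filonov, Levitin, Polterovich and Sher settled the disk
\cite{FLPS_balls}, and very recently Tang and Wang \cite{TanWan} proved
\eqref{eq:Polya}, with strict inequality, for every bounded simply
connected domain.

Much less is known in the presence of holes. The conjecture has been
verified for concentric annuli \cite{FLPS_annuli} and for certain domains
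from which small cubes have been removed \cite{JiaLin}. It holds for
large $k$ when the two-term Weyl law is available, which requires a
regular boundary and a condition on periodic billiard trajectories
\cite{Ivr}. For a boundary of Minkowski dimension $D>1$, the general
remainder estimates \cite{Lap} allow a deficit of order $k^{D/2}$ in
\eqref{eq:Polya}, with a constant depending on the domain.

Our goal is to show that the geometry of the boundary plays no role in
this deficit, and that each hole costs at most the square of a logarithm.
We say that $\Omega$ has \emph{$b$ holes} if its complement in the sphere
$\R^2\cup\{\infty\}$ has $b+1$ connected components.

\begin{theorem}
  \label{thm:all_k}
  There is an absolute constant $C$ such that, for every non-empty open
  set $\Omega\subset\R^2$ of finite area with $b<\infty$ holes and every
  $k\geq1$,
  \begin{equation}
    \label{eq:all_k}
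    \frac{\lambda_k|\Omega|}{4\pi}
    \geq k-C\,b\log^2\Big(3+\frac kb\Big),
  \end{equation}
  where the last term is absent if $b=0$.
\end{theorem}

For almost all $k$ the correction can be removed, and even given the
opposite sign. As usual, a set of positive integers has \emph{density
zero} if it contains $o(K)$ of the first $K$ of them.

\begin{theorem}
  \label{thm:most_k}
  Let $\Omega\subset\R^2$ be a non-empty open set of finite area with
  finitely many holes. Then P\'olya's inequality
  $\lambda_k|\Omega|\geq4\pi k$ holds for all $k$ outside a set of
  density zero. More precisely, for any sequence $a_k=o(\sqrt k)$, the
  set of $k$ for which
  \begin{equation}
    \label{eq:bad}
    \frac{\lambda_k|\Omega|}{4\pi}<k+a_k
  \end{equation}
  has density zero.
\end{theorem}

The condition $a_k=o(\sqrt k)$ cannot be relaxed to $a_k=O(\sqrt k)$,
because for a square the left-hand side of \eqref{eq:bad} is
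$k+O(\sqrt k)$. Since the constant in \eqref{eq:all_k} is absolute, we
also obtain a topological reformulation of the full conjecture. Let
$\lambda_k^*$ be the infimum of $\lambda_k(\Omega)|\Omega|$ over bounded
open sets $\Omega\subset\R^2$.

\begin{corollary}
  \label{cor:reduction}
  Inequality \eqref{eq:Polya} holds for all planar open sets of finite
  area if and only if there are bounded open sets $\Omega_k$ with $o(k)$
  holes such that $\lambda_k(\Omega_k)|\Omega_k|\leq\lambda_k^*+o(k)$.
\end{corollary}

\begin{remark}
  We do not prove \eqref{eq:Polya} for every $k$ when $b\geq1$, and that
  question remains open. For $b=0$, Theorem~\ref{thm:all_k} is the
  theorem of Tang and Wang without the strictness. Their argument follows
  the eigenphases of a unitary transport along the boundary. Ours also
  counts eigenvalues by means of a phase, but does not use their result.
\hfill$\Diamond$\end{remark}

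The method comes from the index theory of boundary conditions. For a
finite-rank change of boundary conditions, the shift in the eigenvalue
count is controlled by the Duistermaat index $\iD$ of three Lagrangian
planes \cite{BCLS_interlacing}, and Berkolaiko, Cox, Latushkin and
Sukhtaiev \cite{BCLS_calculus} reduced the computation of $\iD$ to a few
algebraic rules. In their notation, with $\cG_A$ the graph of a Hermitian
matrix $A$ and $\cG_\infty$ the vertical plane, these rules give
$\iD(\cG_{A'},\cG_A,\cG_\infty)=n_-(A-A')$, where $n_-$ counts negative
eigenvalues. Cutting a planar domain is a perturbation of infinite rank,
and ordinary bracketing loses a number of eigenvalues proportional to the
length of the cut. We avoid this loss by averaging $\iD$ over a loop of
boundary conditions.

A matrix $Q=A+iB$, with $A$ and $B=\im Q$ Hermitian, is
\emph{dissipative} if $B\geq0$. We define its \emph{averaged index} by
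\begin{equation}
  \label{eq:index_def}
  \iA(Q):=\int_\R\iD(\cG_{-tB},\cG_A,\cG_\infty)\,\frac{dt}{\pi(1+t^2)}
  =\int_\R n_-(A+tB)\,\frac{dt}{\pi(1+t^2)}.
\end{equation}

\begin{theorem}
  \label{thm:calculus}
  Let $E$ and $\cK$ be complex Hilbert spaces, with $\dim E<\infty$. The
  averaged index of dissipative matrices on $E$ obeys the following
  rules.
  \begin{enumerate}
  \item \label{item:gluing} (Gluing) If $U_1,U_2\colon E\to\cK$ are
    linear and $\im Q_j\geq U_j^*U_j$ for $j=1,2$, then
    $Q_1+Q_2+2iU_2^*U_1$ is dissipative and
    \begin{equation}
      \label{eq:gluing}
      \iA(Q_1+Q_2+2iU_2^*U_1)\leq\iA(Q_1)+\iA(Q_2).
    \end{equation}
  \item \label{item:evolution} (Evolution) Let $Q(x)$ be continuously
    differentiable and $m(x)$ continuous on $[x_0,x_1]$. Suppose that for
    each $x$ there are linear maps $U,G\colon E\to\cK$, a
    Hilbert--Schmidt operator $L$ and a finite-rank operator $T\geq0$ on
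    $\cK$ such that
    \begin{equation}
      \label{eq:evolution_hyp}
      \im Q\geq U^*U,\qquad
      Q'=G^*G+2iU^*LG-U^*TU,\qquad
      \|L\|_2^2+\tr T\leq m.
    \end{equation}
    Then
    \begin{equation}
      \label{eq:evolution}
      \iA\big(Q(x_1)\big)\leq\iA\big(Q(x_0)\big)
      +\frac1\pi\int_{x_0}^{x_1}m(x)\,dx.
    \end{equation}
  \item \label{item:perturbation} (Perturbation) If $\im Q_j\geq\delta>0$
    for $j=1,2$ and $F\subset E$ is a subspace of codimension at most
    $r$, then
    \begin{equation}
      \label{eq:perturbation}
      \big|\iA(Q_1)-\iA(Q_2)\big|
      \leq r+\frac{\big\|(Q_1-Q_2)_F\big\|_1}{\pi\delta},
    \end{equation}
    where the subscript $F$ denotes compression to $F$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  These rules have classical ancestors. The average in
  \eqref{eq:index_def} and its relation to the argument of a determinant
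  are familiar from the theory of the spectral shift function
  \cite{Pus,GesMak}, and averaging Morse indices over a loop of boundary
  conditions goes back to Bott \cite{Bot}. The triangular matrix behind
  \eqref{eq:gluing} is the Liv\v{s}ic--Brodski\u{\i} coupling of
  dissipative operators \cite{Bro}, while \eqref{eq:evolution} is a
  version of the estimate for a matrix Pr\"ufer angle \cite{Atk}.
\hfill$\Diamond$\end{remark}

\begin{example}
  \label{ex:string}
  For a complex number $Q$ with $\im Q>0$, the definition gives
  $\iA(Q)=\frac1\pi\arg Q$. Now take a string $(0,x)$ fixed at $0$, with
  the form $\int_0^x(|u'|^2-|u|^2)+i|u(x)|^2$, whose last term models an
  absorbing right end. On multiples of the sine function this form is
  represented by $e^{ix}\sin x$, so its averaged index is $x/\pi$ for
  $0<x<\pi$. This is exactly the Weyl term of the string.
\hfill$\Diamond$\end{example}

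In the plane the moving endpoint becomes a vertical chord, and the
absorbing term is built from a square root of $1+\partial_y^2$ whose
kernel is supported on a half-line. Because of this one-sidedness, the
index grows at most at the Weyl rate as a chord advances, and two chords
coming from separate parts of the domain can be joined for free. Only
$O(b)$ junctions are of a different kind. At each of them the error is a
Hankel operator with rapidly decaying singular values.

Theorem~\ref{thm:calculus} is proved in Section~\ref{sec:calculus}. In
Section~\ref{sec:sweep} we carry out the sweep just described, which
results in Proposition~\ref{prop:main}. Theorems~\ref{thm:all_k} and
\ref{thm:most_k} and Corollary~\ref{cor:reduction} are deduced from it in
Section~\ref{sec:Polya}.

\subsection*{Notation}

Inner products are linear in the second argument, and all function spaces
are complex. A matrix $Q$ is identified with the form
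$Q[u]=\langle u,Qu\rangle$, and a scalar with the corresponding multiple
of the identity. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace
and Hilbert--Schmidt norms, and $\chi_I$ for the indicator function of
$I$. Points of the plane are $(x,y)$. The letter $C$ stands for absolute
constants, which may change from line to line.

\section{The calculus of the averaged index}
\label{sec:calculus}

We begin with the properties that $\iA$ inherits from the Morse index and
from the determinant.

\begin{lemma}
  \label{lem:basic}
  Let $Q=A+iB$ be dissipative.
  \begin{enumerate}
  \item \label{item:pullback} For any linear map $S$ from a
    finite-dimensional space into $E$ we have $\iA(S^*QS)\leq\iA(Q)$. If
    $F$ has codimension at most $r$, then
    $\iA(Q_F)\leq\iA(Q)\leq\iA(Q_F)+r$.
  \item \label{item:limit} $\iA(Q+\epsilon+i\epsilon^2)\to\iA(Q)$ as
    $\epsilon\downarrow0$.
  \item \label{item:det} If $B>0$, then $\pi\iA(Q)$ is the sum of the
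    arguments, taken in $(0,\pi)$, of the eigenvalues of $Q$. Along a
    differentiable path of such matrices,
    \begin{equation}
      \label{eq:derivative}
      \pi\,\iA(Q)'=\im\tr\big(Q^{-1}Q'\big).
    \end{equation}
  \end{enumerate}
\end{lemma}

\begin{proof}
  The inequalities in (\ref{item:pullback}) hold for the integrand of
  \eqref{eq:index_def}. For fixed $t$ the number $\epsilon+t\epsilon^2$
  is eventually positive and tends to zero, so
  $n_-(A+tB+\epsilon+t\epsilon^2)\to n_-(A+tB)$. Dominated convergence
  gives (\ref{item:limit}).

  For (\ref{item:det}) we write
  \begin{equation}
    \label{eq:factor}
    Q=B^{1/2}(A_0+i)B^{1/2},\qquad A_0=B^{-1/2}AB^{-1/2}.
  \end{equation}
  Sylvester's law of inertia and the scalar case in
  Example~\ref{ex:string} give $\pi\iA(Q)=\sum_j\arg(\alpha_j+i)$, where
  $\alpha_j$ are the eigenvalues of $A_0$. Thus $\pi\iA$ is a continuous
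  branch of $\arg\det$ on the convex set $\{\im Q>0\}$, which implies
  \eqref{eq:derivative}. The eigenvalues of $Q$ lie in the open upper
  half-plane, and the sum of their arguments is another such branch. The
  two branches agree at $Q=i$, hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:calculus}]
  For the gluing rule, consider on $E\oplus E$ the matrix
  \[
    \mathsf Q=\begin{pmatrix}Q_1&0\\2iU_2^*U_1&Q_2\end{pmatrix},
    \qquad
    \im\mathsf Q=
    \begin{pmatrix}\im Q_1&U_1^*U_2\\U_2^*U_1&\im Q_2\end{pmatrix}.
  \]
  It is dissipative, since
  $\im\mathsf Q[(u_1,u_2)]\geq\|U_1u_1+U_2u_2\|^2$. The eigenvalues of
  $\mathsf Q+\epsilon+i\epsilon^2$ are those of its diagonal blocks, so
  parts (\ref{item:det}) and (\ref{item:limit}) of Lemma~\ref{lem:basic}
  yield $\iA(\mathsf Q)=\iA(Q_1)+\iA(Q_2)$. Pulling $\mathsf Q$ back by
  $u\mapsto(u,u)$ gives \eqref{eq:gluing}.

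  In the evolution rule we may assume $\im Q>0$, because adding
  $\epsilon+i\epsilon^2$ preserves \eqref{eq:evolution_hyp} and
  Lemma~\ref{lem:basic}(\ref{item:limit}) applies at both endpoints. Put
  $Z=GQ^{-1}U^*$. From
  \[
    \im Q^{-1}=-Q^{-1}(\im Q)(Q^{-1})^*\leq-Q^{-1}U^*U(Q^{-1})^*
  \]
  we get $\im\tr(Q^{-1}G^*G)\leq-\|Z\|_2^2$. Moreover,
  $\|UQ^{-1}U^*\|\leq1$ by \eqref{eq:factor}, as $UB^{-1/2}$ and
  $(A_0+i)^{-1}$ are contractions. Therefore \eqref{eq:derivative} gives
  \[
    \pi\,\iA(Q)'\leq-\|Z\|_2^2+2\re\tr(ZL)+\tr T
    \leq\|L\|_2^2+\tr T\leq m,
  \]
  and \eqref{eq:evolution} follows by integration.

  Finally, every matrix on the segment joining $(Q_1)_F$ to $(Q_2)_F$ has
  imaginary part at least $\delta$, so its inverse has norm at most
  $1/\delta$. By \eqref{eq:derivative}, the indices of the two
  compressions differ by at most $\|(Q_1-Q_2)_F\|_1/(\pi\delta)$. Both
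  differences $\iA(Q_j)-\iA((Q_j)_F)$ lie in $[0,r]$, which proves
  \eqref{eq:perturbation}.
\end{proof}

\section{Sweeping a polygon by chords}
\label{sec:sweep}

In this section the spectral parameter is $1$, so the form of interest is
\[
  \form[u]=\int_{\R^2}\big(|\nabla u|^2-|u|^2\big).
\]
By a \emph{polygon} we mean a bounded open set $P$, not necessarily
connected, which is the interior of its closure and is bounded by
finitely many disjoint simple closed polygonal curves. We also require
its corners to have distinct abscissas. A \emph{chord} is a component of
the intersection of $P$ with a vertical line. For $u\in C_c^\infty(P)$
and a vertical segment $I$ with abscissa $x$ and endpoints on
$\partial P$, we identify $I$ with an interval of the $y$-axis and set
\[
  u_I:=\chi_I\,u(x,\cdot)\in C_c^\infty(\R).
\]
Let $R$ be the Fourier multiplier on $L^2(\R)$ with symbol
$(1-\eta^2)_+^{1/2}$.

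The proof of Theorem~\ref{thm:most_k} requires one more ingredient. Take
an open horizontal segment $J\times\{y_0\}\subset P$ and a continuous,
compactly supported function $w\colon J\to L^2(\R)$, and let $I(x)$ be
the chord through $(x,y_0)$. We call the form
\begin{equation}
  \label{eq:probe}
  u\mapsto\int_J\big|\big\langle w(x),R^{1/2}u_{I(x)}\big\rangle\big|^2dx
\end{equation}
a \emph{probe} of \emph{weight} $\int_J\|w(x)\|^2dx$. Below, $\probe$ is
a finite sum of probes and $\wt\probe$ is the sum of their weights. For
Theorem~\ref{thm:all_k} it is enough to take $\probe=0$.

\begin{proposition}
  \label{prop:main}
  Let $P$ be a polygon with at most $b$ holes and let
  $0<\epsilon\leq1/3$. Suppose $E\subset C_c^\infty(P)$ is a
  finite-dimensional subspace on which
  \begin{equation}
    \label{eq:main_hyp}
    \|\nabla u\|\leq2\|u\|,\qquad
    \form[u]-\probe[u]\leq-2\epsilon\|u\|^2.
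  \end{equation}
  Then
  \begin{equation}
    \label{eq:main}
    (1-\epsilon)\dim E\leq\frac{|P|}{4\pi}+\frac{\wt\probe}{\pi}
    +C\,b\log^2\epsilon.
  \end{equation}
\end{proposition}

We fix $P$, $\epsilon$, $E$ and $\probe$ until the end of the section.
All forms are regarded as matrices on $E$, equipped with the inner
product of $L^2(\R^2)$.

\subsection{A one-sided square root}

Let $\kappa(t)=J_1(t)/t$, where $J_1$ is the Bessel function. This
function is integrable on $(0,\infty)$ and has Laplace transform
$\sqrt{s^2+1}-s$ for $\re s>0$, see \cite[Sec.~13.2]{Wat}. We define
\begin{equation}
  \label{eq:M_def}
  (Mf)(y)=f'(y)+\int_0^\infty\kappa(t)f(y-t)\,dt.
\end{equation}
Letting $s\to i\eta$, we see that $M$ is the Fourier multiplier with
symbol $\sqrt{1-\eta^2}$ for $|\eta|\leq1$ and
$i\operatorname{sgn}(\eta)\sqrt{\eta^2-1}$ for $|\eta|>1$. Consequently
\begin{equation}
  \label{eq:M_square}
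  M^2=1+\partial_y^2,\qquad M+M^*=2R.
\end{equation}
Comparing the kernels in the second identity gives
\begin{equation}
  \label{eq:kappa}
  \kappa(t)=\frac1\pi\int_{-1}^1\sqrt{1-\eta^2}\,e^{i\eta t}\,d\eta.
\end{equation}

\begin{lemma}
  \label{lem:root}
  Let $I$ be a bounded interval and $f\in C_c^\infty(I)$. Then
  \begin{equation}
    \label{eq:local}
    \langle M^*f,Mf\rangle_{L^2(I)}=\|f\|^2-\|f'\|^2,
    \qquad
    \big\|R^{1/2}\chi_I\big\|_2^2=\frac{|I|}4.
  \end{equation}
  If $f_1,f_2\in C_c^\infty(\R)$ are supported below and above some
  point, respectively, then
  \begin{equation}
    \label{eq:cross}
    \langle f_1,Mf_2\rangle=0,\qquad
    \langle f_2,Mf_1\rangle=2\langle f_2,Rf_1\rangle.
  \end{equation}
\end{lemma}

\begin{proof}
  By \eqref{eq:M_def}, $Mf$ vanishes below the support of $f$ and $M^*f$
  vanishes above it. Their product therefore vanishes outside $I$, so the
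  inner product in \eqref{eq:local} may be taken over $\R$, where it
  equals $\langle f,M^2f\rangle$. The same support property and
  \eqref{eq:M_square} give \eqref{eq:cross}. The squared Hilbert--Schmidt
  norm is $\frac{|I|}{2\pi}\int_{-1}^1\sqrt{1-\eta^2}\,d\eta=|I|/4$.
\end{proof}

The interaction in \eqref{eq:cross} is described by the Hankel operator
$H$ on $L^2(0,\infty)$ with kernel $\kappa(t+t')$. It can be approximated
at the root-exponential rate familiar from Newman's theorem \cite{New}.

\begin{lemma}
  \label{lem:Hankel}
  For every integer $n\geq1$ there is an operator $H_n$ of rank at most
  $2n^2$ such that $\|H-H_n\|_1\leq C2^{-n/2}$.
\end{lemma}

\begin{proof}
  For $\im\eta>0$ let $K_\eta$ be the rank-one operator with kernel
  $e^{i\eta(t+t')}$. It is holomorphic in $\eta$ with values in the trace
  class, and $\|K_\eta\|_1=1/(2\im\eta)$. We move the contour in
  \eqref{eq:kappa} to the two segments $\eta=\pm(1-s)+is$, $0<s\leq1$. On
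  them $|1-\eta^2|\leq Cs$, so
  \[
    H=\frac1\pi\int\sqrt{1-\eta^2}\,K_\eta\,d\eta
  \]
  converges in trace norm, and the part $s<2^{-n}$ contributes at most
  $C2^{-n/2}$.

  The rest of the contour consists of $2n$ pieces
  $2^{-j-1}\leq s\leq2^{-j}$, $0\leq j<n$. Let $\eta_0$ be the midpoint
  of one piece and $s_0=\im\eta_0$. The piece lies within distance
  $\sqrt2s_0/3$ of $\eta_0$, while $\|K_\eta\|_1\leq3/(2s_0)$ on the disk
  $|\eta-\eta_0|\leq2s_0/3$. By Cauchy's estimates, the first $n$ terms
  of the Taylor series at $\eta_0$ approximate $K_\eta$ on the piece with
  error at most $C2^{-n/2}/s$. These terms have range in the span of
  $t^le^{i\eta_0t}$, $0\leq l<n$. We obtain $H_n$ by integrating the
  Taylor polynomials over all $2n$ pieces, with a total error of at most
  $C2^{-n/2}\int_0^1s^{-1/2}\,ds$.
\end{proof}

\subsection{Bands and forks}

Consider the corners of $P$ at which the abscissa has a local extremum
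along $\partial P$. Such a corner is a \emph{tip} if its interior angle
is less than $\pi$, and a \emph{fork} otherwise. At a fork $p$ two chords
end, $I_1$ from below and $I_2$ from above, and we put
$I_0=I_1\cup\{p\}\cup I_2$. Cutting along these chords for all forks
divides $P$ into finitely many \emph{bands}
\[
  X=\{(x,y):x_0<x<x_1,\ y_-(x)<y<y_+(x)\},
\]
with $y_\pm$ continuous and piecewise linear. Each of the two ends of a
band is a tip or one of the segments $I_0,I_1,I_2$ of a fork. Three bands
meet at a fork: the \emph{wide arm} ends in $I_0$, and the two
\emph{narrow arms}, which lie on the other side of $I_0$, end in $I_1$
and $I_2$. Since the elements of $E$ vanish near $\partial P$, we have
$u_{I_0}=u_{I_1}+u_{I_2}$. We treat a tip as a segment $I$ with $u_I=0$.

For a union $X$ of bands, let $\form_X$ be the Hermitian form obtained
from $\form-\probe$ by integrating only over $X$ and over the parts of
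the probing segments that lie in $X$. Let $c(X)$ be the corresponding
part of $|P|/(4\pi)+(\wt\probe)/\pi$. Both quantities are additive in
$X$.

To a segment $I$ as above we attach two \emph{fronts},
\[
  \front_I^+[u]=i\langle u_I,Mu_I\rangle,\qquad
  \front_I^-[u]=i\langle u_I,M^*u_I\rangle,
\]
which we say are \emph{directed} to the right and to the left,
respectively. Writing $U_Iu=R^{1/2}u_I$, we have from
\eqref{eq:M_square}
\begin{equation}
  \label{eq:fronts}
  \im\front_I^\pm=U_I^*U_I,\qquad
  \front_I^++\front_I^-=2iU_I^*U_I.
\end{equation}

\begin{lemma}
  \label{lem:moves}
  Let $Q_1$ and $Q_2$ be dissipative.
  \begin{enumerate}
  \item \label{item:band} (Crossing a band) If $X$ is a band with ends
    $I$ and $I'$, and $\sigma\in\{+,-\}$ is the direction from $I$ to
    $I'$, then
    \[
      \iA(Q_1+\form_X+\front_{I'}^\sigma)
      \leq\iA(Q_1+\front_I^\sigma)+c(X).
    \]
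  \item \label{item:cancel} (Cancelling opposite fronts)
    \[
      \iA(Q_1+Q_2)\leq\iA(Q_1+\front_I^+)+\iA(Q_2+\front_I^-).
    \]
  \item \label{item:fork} (Joining at a fork) At a fork, let $\front_1$
    and $\front_2$ be the fronts at the ends of any two arms, directed
    out of these arms. Let $\front_3$ be the front at the end of the
    third arm, directed into that arm. Then
    \[
      \iA(Q_1+Q_2+\front_3)\leq\iA(Q_1+\front_1)+\iA(Q_2+\front_2).
    \]
  \item \label{item:paid} (Exchanging at a fork) If
    $\im Q_1\geq\epsilon^2$, then at any fork
    \[
      \big|\iA(Q_1+\front_{I_0}^+)
      -\iA(Q_1+\front_{I_1}^++\front_{I_2}^+)\big|
      \leq C\log^2\epsilon.
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  For (\ref{item:band}) assume first that $\sigma=+$. Let $I(x)$ be the
  chord of $X$ with abscissa $x$ and put $f=u_{I(x)}$. Because $u$
  vanishes near $\partial P$, this is a smooth function on
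  $[x_0,x_1]\times\R$, and $\dot f=\partial_xf$ is supported in $I(x)$.
  Let $Q(x)$ be the sum of $Q_1$, the front $\front^+_{I(x)}$, and the
  part of $\form_X$ coming from abscissas less than $x$. With
  $U=U_{I(x)}$ we have $\im Q(x)\geq U^*U$.

  The probes contribute $-U^*TU$ to $Q'(x)$, where $T$ is the sum of the
  operators $w(x)\langle w(x),\cdot\,\rangle$ over the probes whose
  segments meet $I(x)$. By \eqref{eq:local}, the remaining contribution
  to $Q'(x)[u]$ is
  \begin{align*}
    \|\dot f\|^2+\|\partial_yf\|^2-\|f\|^2
    +i\langle\dot f,Mf\rangle+i\langle M^*f,\dot f\rangle
    &=\big\langle\dot f-iM^*f,\ \dot f+iMf\big\rangle_{L^2(I(x))}\\
    &=\|Gu\|^2+2i\langle Rf,Gu\rangle,
  \end{align*}
  where $Gu:=\chi_{I(x)}(\dot f+iMf)$ and we used
  $\dot f-iM^*f=\dot f+iMf-2iRf$. Thus \eqref{eq:evolution_hyp} holds
  with $L=R^{1/2}\chi_{I(x)}$ and $m(x)=|I(x)|/4+\tr T$. Since
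  $\frac1\pi\int m=c(X)$, the claim is \eqref{eq:evolution}. For
  $\sigma=-$ we replace $x$ by $-x$ and interchange $M$ and $M^*$.

  Part (\ref{item:cancel}) follows from \eqref{eq:fronts} and
  \eqref{eq:gluing} with $U_1=U_I$ and $U_2=-U_I$.

  For (\ref{item:fork}), abbreviate $U_j=U_{I_j}$, so that $U_0=U_1+U_2$,
  and let $\sigma$ be the direction from the narrow arms to the wide one.
  By \eqref{eq:cross},
  \begin{equation}
    \label{eq:fork_identity}
    \front_{I_0}^\sigma
    =\front_{I_1}^\sigma+\front_{I_2}^\sigma+2iU_j^*U_l,\qquad
    \front_{I_0}^{-\sigma}
    =\front_{I_1}^{-\sigma}+\front_{I_2}^{-\sigma}+2iU_l^*U_j,
  \end{equation}
  where $(j,l)=(2,1)$ if $\sigma=+$ and $(j,l)=(1,2)$ if $\sigma=-$. If
  the third arm is the wide one, the first identity and \eqref{eq:gluing}
  give the result. The second identity, combined with \eqref{eq:fronts},
  can be rewritten in the two forms
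  \[
    \front_{I_j}^{-\sigma}
    =\front_{I_0}^{-\sigma}+\front_{I_l}^{\sigma}-2iU_l^*U_0,\qquad
    \front_{I_l}^{-\sigma}
    =\front_{I_0}^{-\sigma}+\front_{I_j}^{\sigma}-2iU_0^*U_j.
  \]
  These cover the other two cases, since in \eqref{eq:gluing} we are free
  to relabel the summands and to change the sign of one of the maps.

  In (\ref{item:paid}), let $y_0$ be the ordinate of the fork and define
  $S_1,S_2\colon E\to L^2(0,\infty)$ by $(S_1u)(t)=u_{I_1}(y_0-t)$ and
  $(S_2u)(t)=u_{I_2}(y_0+t)$. By \eqref{eq:M_def} and \eqref{eq:cross},
  the two matrices being compared differ by $iS_2^*HS_1$. The first
  condition in \eqref{eq:main_hyp} gives
  \[
    \|u(x,\cdot)\|_{L^2(\R)}^2\leq\|u\|\,\|\partial_xu\|\leq2\|u\|^2,
  \]
  so $\|S_j\|\leq\sqrt2$. Using Lemma~\ref{lem:Hankel}, choose
  $n\leq C|\log\epsilon|$ with $\|H-H_n\|_1\leq\epsilon^2$. The subspace
  $F=\ker(H_nS_1)$ has codimension at most $2n^2$, and the compression of
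  $S_2^*HS_1$ to $F$ has trace norm at most $2\epsilon^2$. Now
  \eqref{eq:perturbation} with $\delta=\epsilon^2$ bounds the difference
  of the indices by $2n^2+1$.
\end{proof}

Joining is free, but it applies only to fronts that belong to two
separate matrices. Exchanging takes place within a single matrix and has
a price. It remains to organize the sweep so that few exchanges are
needed.

\subsection{The order of the sweep}

Let $\Gamma$ be the graph whose vertices are the tips and forks and whose
edges are the bands. This is the Reeb graph of the function $x$ on $P$.
It is homotopy equivalent to $P$, so its cycle rank is at most $b$.

A \emph{branch} consists of an edge that lies on no cycle, together with
the whole part of $\Gamma$ on one side of that edge, provided this part
is a tree. The opposite end of the edge is the \emph{mouth} of the
branch. We identify a branch with the union $X$ of its bands, and set
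$Q_X=\form_X+\front$, where $\front$ is the front at the mouth directed
out of $X$.

\begin{lemma}
  \label{lem:branch}
  For every branch $X$ we have $\iA(Q_X)\leq c(X)$.
\end{lemma}

\begin{proof}
  We use induction on the number of edges. Let $X_0$ be the band that
  ends at the mouth. If its other end is a tip, then $X=X_0$ and we apply
  Lemma~\ref{lem:moves}(\ref{item:band}) with $Q_1=0$. Otherwise that end
  is at a fork, where $X_0$ meets the mouths of two smaller branches. We
  join these by Lemma~\ref{lem:moves}(\ref{item:fork}) and then cross
  $X_0$.
\end{proof}

A component of $\Gamma$ that is a tree can be viewed as a branch whose
mouth is a tip, and then $Q_X=\form_X$. The \emph{core} of $\Gamma$ is
what remains after deleting the tree components and repeatedly removing
vertices of degree one. Its vertices are forks, and their degree in the
core is two or three. At a vertex of degree two, the third arm carries a
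branch. We call a vertex of degree two a \emph{turn} if its core edges
are the two narrow arms. A walk along the core through a vertex of degree
two reverses its horizontal direction exactly when that vertex is a turn.

\begin{lemma}
  \label{lem:order}
  One can mark at most $11b$ vertices of the core and orient its edges so
  that
  \begin{enumerate}
  \item there are no directed cycles;
  \item every core edge at a marked vertex is oriented to the right;
  \item every unmarked vertex has degree two, with one incoming and one
    outgoing edge.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Consider a component of the core with cycle rank $g$. If $g=1$, it is a
  cycle, and we mark its leftmost and rightmost vertices. Both are turns.
  Each of the two paths from the former to the latter starts and ends by
  moving to the right, so it has an even number of turns in its interior.
  If $g\geq2$, the component has $2g-2$ vertices of degree three,
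  connected by $3g-3$ paths. We mark these vertices and, on each path
  that has turns, the first and the last turn. If the number of turns on
  the path is odd and at least three, we mark the second turn as well. In
  both cases there are at most $11g$ marks.

  The marks divide the core into paths, which we call links. Each link
  has an even number of interior turns, and if this number is positive
  then both of its endpoints are turns. By the first property, the first
  and last edges of a link are traversed in the same horizontal
  direction. We orient the whole link so that this direction is to the
  right, which gives (2) and (3).

  A directed cycle would be a union of links. By (2), a marked turn is a
  source or a sink of the core, so the cycle could only use links without
  interior turns. But the abscissa strictly increases along such links.
  This proves (1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
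  Put $N=\dim E$. We build a matrix $Q$ in steps, starting from
  $Q=\epsilon+i\epsilon^2$, whose index is
  $\frac N\pi\arctan\epsilon\leq N\epsilon/\pi$. First we add $Q_X$ for
  each tree component $X$. By \eqref{eq:gluing} with $U_1=U_2=0$ and
  Lemma~\ref{lem:branch}, this raises the index by at most $c(X)$.

  We then visit the vertices of the core in an order compatible with the
  orientation of Lemma~\ref{lem:order}. Between visits, $Q$ is the sum of
  $\epsilon+i\epsilon^2$, the forms $\form_X$ of the bands included so
  far, and one front for each core edge leading from a visited vertex to
  an unvisited one. This front sits at the terminal end of the edge and
  is directed along it. In particular, whichever fronts we remove from
  $Q$, what is left has imaginary part at least $\epsilon^2$.

  When a vertex is visited, $Q$ contains the fronts of all its incoming
  core edges. We replace them by the fronts at the initial ends of the
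  outgoing core edges, and at the same time include the branch $X$
  attached to the vertex, if there is one. There are four cases.
  \begin{enumerate}
  \item At an unmarked vertex we join $Q$ and $Q_X$ by
    Lemma~\ref{lem:moves}(\ref{item:fork}).
  \item At a vertex of degree three all fronts are directed to the right.
    We exchange $\front^+_{I_0}$ for $\front^+_{I_1}+\front^+_{I_2}$, or
    vice versa, by Lemma~\ref{lem:moves}(\ref{item:paid}).
  \item At a marked turn that is a source, the branch lies on the left
    and $Q_X=\form_X+\front^+_{I_0}$. We add $Q_X$ to $Q$, using
    \eqref{eq:gluing} with $U_1=U_2=0$, and then exchange
    $\front^+_{I_0}$ for $\front^+_{I_1}+\front^+_{I_2}$.
  \item At a marked turn that is a sink, the branch lies on the right and
    $Q_X=\form_X+\front^-_{I_0}$. We exchange
    $\front^+_{I_1}+\front^+_{I_2}$ for $\front^+_{I_0}$ and then cancel
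    it against the front of $Q_X$ by
    Lemma~\ref{lem:moves}(\ref{item:cancel}).
  \end{enumerate}
  In view of Lemma~\ref{lem:branch}, the index rises by at most $c(X)$
  for the branch, plus $C\log^2\epsilon$ if the vertex is marked. We end
  the visit by crossing each outgoing band, using
  Lemma~\ref{lem:moves}(\ref{item:band}).

  After the last visit every band has been included exactly once and no
  fronts remain. Hence
  \[
    \iA\big(\form-\probe+\epsilon+i\epsilon^2\big)
    \leq\frac{N\epsilon}\pi+\frac{|P|}{4\pi}+\frac{\wt\probe}\pi
    +Cb\log^2\epsilon.
  \]
  By \eqref{eq:main_hyp}, each eigenvalue of the matrix on the left has
  real part at most $-\epsilon$ and imaginary part $\epsilon^2$, so its
  argument is at least $\pi-\epsilon$. The left-hand side is therefore at
  least $N(1-\epsilon/\pi)$, and \eqref{eq:main} follows since $2/\pi<1$.
\end{proof}

\section{Lower bounds for Dirichlet eigenvalues}
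\label{sec:Polya}

Throughout this section $\Omega$ has finite area and $b$ holes, and we
write
\[
  W_k=\frac{\lambda_k|\Omega|}{4\pi}.
\]
This quantity does not change when $\Omega$ is dilated.

\subsection{Proofs of Theorem~\ref{thm:all_k} and
  Corollary~\ref{cor:reduction}}

\begin{lemma}
  \label{lem:polygon}
  Every compact subset of $\Omega$ lies in a polygon $P\subset\Omega$
  with at most $b$ holes.
\end{lemma}

\begin{proof}
  Cover the compact set by finitely many squares of a fine grid, and
  enlarge them slightly to open squares. Their union has closure in
  $\Omega$ and is bounded by disjoint simple closed curves. Add to it all
  components of its complement that are contained in $\Omega$. Each
  remaining component of the complement in the sphere meets the
  complement of $\Omega$, and so contains one of its $b+1$ components.
  Finally, move the corners slightly to make their abscissas distinct.
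\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all_k}]
  Let $0<\epsilon\leq1/3$ and dilate $\Omega$ so that
  $\lambda_k<1-2\epsilon$. By the min-max principle, there is a
  $k$-dimensional space $E\subset C_c^\infty(\Omega)$ satisfying
  \eqref{eq:main_hyp} with $\probe=0$. Lemma~\ref{lem:polygon} and
  Proposition~\ref{prop:main} give
  \[
    (1-\epsilon)k\leq\frac{|\Omega|}{4\pi}+Cb\log^2\epsilon
    =\frac{W_k}{\lambda_k}+Cb\log^2\epsilon.
  \]
  Letting $\lambda_k\uparrow1-2\epsilon$, we obtain
  \[
    W_k\geq(1-3\epsilon)k-Cb\log^2\epsilon.
  \]
  If $b=0$ we let $\epsilon\to0$. Otherwise we take
  $\epsilon=(3+k/b)^{-1}$, for which $\epsilon k\leq b$ and
  $\log^2\epsilon\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reduction}]
  If \eqref{eq:Polya} always holds, then by Weyl's law we can take every
  $\Omega_k$ to be a square. Conversely, given such sets $\Omega_k$,
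  Theorem~\ref{thm:all_k} implies $\liminf\lambda_k^*/k\geq4\pi$, because
  $t\log^2(3+1/t)\to0$ as $t\to0$. We now argue as in \cite{ColElS}. For
  a bounded $\Omega$, the union of $n$ disjoint copies of $\Omega$ shows
  that $\lambda^*_{nk}\leq n\lambda_k(\Omega)|\Omega|$. Dividing by $n$
  and letting $n\to\infty$ gives \eqref{eq:Polya}. Unbounded sets are
  handled by exhaustion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:most_k}}

If two nearby indices $k$ and $k+r$ both satisfy \eqref{eq:bad}, then the
eigenvalues $\lambda_{k+1},\dots,\lambda_{k+r}$ can exceed the level
$4\pi k/|\Omega|$ only slightly. We will pull most of them down with
probes of total weight $o(r)$, in contradiction with
Proposition~\ref{prop:main}. For this we need to know that probes detect
most eigenfunctions.

Let $\varphi_j$ be orthonormal Dirichlet eigenfunctions of $\Omega$ with
eigenvalues $\lambda_j$. Let $\Pi_s$ denote the Fourier projection, in
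the variable $y$, onto the frequencies $|\eta|\leq s$.

\begin{lemma}
  \label{lem:visible}
  For every $\delta>0$ there exist $\gamma\in(0,1)$ and functions
  $\psi_1,\dots,\psi_p\in C_c^\infty(\Omega)$, with values in $[0,1]$ and
  supported in disjoint open axis-parallel squares whose closures lie in
  $\Omega$, such that the numbers
  \[
    e_j:=\Big\|\Big(1-\sum_{\nu=1}^p\psi_\nu\Big)\varphi_j\Big\|
    +\sum_{\nu=1}^p
    \Big\|\big(1-\Pi_{\gamma\sqrt{\lambda_j}}\big)\psi_\nu\varphi_j\Big\|
  \]
  satisfy $\limsup_{K\to\infty}K^{-1}\sum_{j\leq K}e_j^2\leq\delta$.
\end{lemma}

\begin{proof}
  Since $\Omega$ contains a square, $\lambda_K=O(K)$. The Dirichlet heat
  kernel is bounded by the free one, and taking the time $1/\lambda_K$
  gives $\sum_{j\leq K}|\varphi_j|^2\leq C\lambda_K$ pointwise. So the
  first term of $e_j$ has arbitrarily small mean square once
  $\sum_\nu\psi_\nu=1$ outside a subset of $\Omega$ of sufficiently small
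  area. We fix such functions. It remains to show, for each
  $\psi=\psi_\nu$, that the upper limit of the mean square of the
  corresponding term tends to zero as $\gamma\to1$.

  Write $\gamma^2=1-\tau$ and let $(\xi,\eta)$ be the variables dual to
  $(x,y)$. We have
  $\|(\Delta+\lambda_j)(\psi\varphi_j)\|=O(\sqrt{\lambda_j})$. Therefore
  the norm of $\widehat{\psi\varphi_j}$ on the region
  $\xi^2+\eta^2>(1+\tau)\lambda_j$ tends to zero as $j\to\infty$. If
  $\Lambda\leq\lambda_j<(1+\tau)\Lambda$, the other frequencies with
  $|\eta|>\gamma\sqrt{\lambda_j}$ lie in the set
  \[
    \big\{\xi^2+\eta^2\leq(1+\tau)^2\Lambda,\ \
    \eta^2\geq(1-\tau)\Lambda\big\},
  \]
  whose area is at most $C\tau^{3/2}\Lambda$. By Bessel's inequality,
  $\sum_j|\widehat{\psi\varphi_j}|^2\leq C\|\psi\|^2$ pointwise. Summing
  over the integer powers $\Lambda\leq\lambda_K$ of $1+\tau$, we find
  \[
    \sum_{j\leq K}
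    \Big\|\big(1-\Pi_{\gamma\sqrt{\lambda_j}}\big)\psi\varphi_j\Big\|^2
    \leq C\tau^{1/2}\|\psi\|^2\lambda_K+o(K),
  \]
  which gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:most_k}]
  Call an index \emph{bad} if it satisfies \eqref{eq:bad}, and suppose
  the bad indices do not have density zero. Then there are $\rho>0$ and
  arbitrarily large $K$ such that $(K,2K]$ contains at least $\rho K$ bad
  indices. All limits below are taken along these $K$. We apply
  Lemma~\ref{lem:visible} with $\delta=\rho^2/3000$ and fix
  $\gamma'\in(\gamma,1)$. Put $a=\max_{K<j\leq2K}|a_j|$, and choose
  integers $n=n(K)$ with
  \[
    a+\log^2K=o(n),\qquad n=o(\sqrt K).
  \]

  We first select two bad indices. Divide $(K,2K]$ into at most $2K/n$
  blocks of at most $n$ consecutive integers. The blocks with fewer than
  $\rho n/4$ bad indices contain at most $\rho K/2$ of them in total, so
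  there are at least $\rho K/(2n)$ other blocks. For large $K$ we have
  $\sum_{j\leq2K}e_j^2\leq3\delta K$, so on one of these other blocks the
  sum of the $e_j^2$ is at most $6\delta n/\rho$. Let $k$ and $k+r$ be
  its first and last bad indices, and set
  $\mathcal J=\{k+1,\dots,k+r\}$. For large $K$,
  \begin{equation}
    \label{eq:block}
    \frac{\rho n}5\leq r\leq n,\qquad a\leq\frac r{12},\qquad
    \sum_{j\in\mathcal J}e_j^2\leq\frac{30\delta r}{\rho^2}
    =\frac r{100}.
  \end{equation}

  Next we dilate $\Omega$, together with the functions $\psi_\nu$ and the
  normalized eigenfunctions, so that
  \[
    \frac{|\Omega|}{4\pi}=m:=k+\frac r3,
    \qquad\text{and put}\qquad\mu=\frac r{4m}.
  \]
  The numbers $e_j$ are unchanged, and the sum $\ell$ of the side lengths
  of the $p$ squares becomes $O(\sqrt K)$. Since $\lambda_j=W_j/m$ and
  both $k$ and $k+r$ are bad, \eqref{eq:block} gives $\lambda_k<1-\mu$
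  and $\lambda_{k+r}<1+3\mu$. Hence
  \begin{equation}
    \label{eq:trial}
    \|\nabla u\|<2\|u\|,\qquad
    \form[u]<-\mu\|u\|^2
    +4\mu\sum_{j\in\mathcal J}|\langle\varphi_j,u\rangle|^2
  \end{equation}
  for all non-zero $u$ in the span of $\varphi_1,\dots,\varphi_{k+r}$. By
  approximation in $H_0^1(\Omega)$, the same holds on some space
  $E_1\subset C_c^\infty(\Omega)$ of dimension $k+r$. Let $P$ be a
  polygon, provided by Lemma~\ref{lem:polygon}, that contains the
  supports of the elements of $E_1$ and the closures of the squares.

  We now construct the probes. Let $J_\nu$ be the projection of the
  $\nu$-th square to the $x$-axis. For $x\in J_\nu$, let $I_\nu(x)$ be
  the chord of $P$ with abscissa $x$ that crosses this square. For
  $j\in\mathcal J$ and $u\in E_1$ define
  \[
    l_j(u)=\sum_{\nu=1}^p\int_{J_\nu}
    \big\langle(\Pi_{\gamma'}\psi_\nu\varphi_j)(x,\cdot),
    \,u_{I_\nu(x)}\big\rangle\,dx.
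  \]
  Without the projection $\Pi_{\gamma'}$, the right-hand side would equal
  $\sum_\nu\langle\psi_\nu\varphi_j,u\rangle$. Since $\mu\to0$, we have
  $\gamma\sqrt{\lambda_j}\leq\gamma'$ for large $K$, and therefore
  \[
    \big|l_j(u)-\langle\varphi_j,u\rangle\big|\leq e_j\|u\|.
  \]
  It follows from \eqref{eq:block} that the non-negative form
  $\sum_{j\in\mathcal J}|l_j(u)-\langle\varphi_j,u\rangle|^2$ has trace
  at most $r/100$ on $E_1$. So it is bounded by $\|u\|^2/16$ on a
  subspace $E\subset E_1$ of codimension at most $16r/100\leq r/6$. On
  this subspace \eqref{eq:trial} gives
  \begin{equation}
    \label{eq:lowered}
    \form[u]-8\mu\sum_{j\in\mathcal J}|l_j(u)|^2\leq-\frac\mu2\|u\|^2.
  \end{equation}

  On the range of $\Pi_{\gamma'}$ the operator $R$ is bounded below by
  $(1-\gamma'^2)^{1/2}$, so we may set
  \[
    w_{\nu j}(x)=(8\mu\ell)^{1/2}\,
    R^{-1/2}(\Pi_{\gamma'}\psi_\nu\varphi_j)(x,\cdot),
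    \qquad x\in J_\nu.
  \]
  Let $\probe$ be the sum of the probes \eqref{eq:probe} defined by these
  functions on the horizontal midlines of the squares. The
  Cauchy--Schwarz inequality gives
  $8\mu\sum_j|l_j(u)|^2\leq\probe[u]$, while
  \[
    \wt\probe\leq\frac{8\mu\ell r}{(1-\gamma'^2)^{1/2}}
    =O\Big(\frac{r^2}{\sqrt K}\Big)=o(r).
  \]
  By \eqref{eq:trial} and \eqref{eq:lowered},
  Proposition~\ref{prop:main} applies with $\epsilon=\mu/4$. We have
  $\epsilon\dim E\leq2m\epsilon=r/8$ and
  $\log^2\epsilon=O(\log^2K)=o(r)$, so \eqref{eq:main} yields
  \[
    k+r-\frac r6-\frac r8\leq(1-\epsilon)\dim E\leq k+\frac r3+o(r).
  \]
  This is false for large $K$, and the theorem is proved.
\end{proof}

\end{document}
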